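# The sharp range for the parabolic Harnack inequality in anisotropic diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the intrinsic Harnack inequality holds for $u_t=\sum_i\partial_i(|\partial_iu|^{p_i-2}\partial_iu)$, with all $p_i>1$, if and only if $\max\{2,p_1,\dots,p_N\}<\bar p(1+1/N)$. Here $\bar p$ is the harmonic mean of the exponents. This extends the theorem of Ciani, Mosconi and Vespri from slow diffusion to fast and mixed diffusion, and answers their question about larger gaps in the negative. The inequality also holds for a class of monotone operators that are only measurable in time. Measurable dependence on $x$ cannot be allowed: we construct a bounded discontinuous stationary solution.

## 1. Introduction

Let $N\ge2$ and $p_1,\dots,p_N\in(1,\infty)$. We study
$$\partial_tu=\sum_{i=1}^N\partial_i\big(|\partial_iu|^{p_i-2}\partial_iu\big).\tag{1.1}$$
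Put
$$\bar p=\Big(\frac1N\sum_i\frac1{p_i}\Big)^{-1},\qquad P=\bar p\Big(1+\frac1N\Big),\qquad p_+=\max\{2,p_1,\dots,p_N\}.$$
For a height $h>0$ and a time $\tau>0$, define
$$r_i(h,\tau)=(h^{p_i-2}\tau)^{1/p_i},\qquad K(h,\tau)=\prod_i(-r_i,r_i),\qquad Q(h,\tau)=K(h,\tau)\times(-\tau,\tau).$$
A solution "in" a bounded set always means a solution in a neighbourhood of its closure.

The *intrinsic Harnack inequality* asserts that there are constants $C_1\ge1$ and $C_3\ge C_2\ge1$ with the following property. If $M=u(x_0,t_0)/C_1>0$ and $u\ge0$ is a solution in $(x_0,t_0)+Q(M,C_3\tau)$, then
$$\frac1{C_3}\sup_{x_0+K(M,\tau)}u(\cdot,t_0-C_2\tau)\le u(x_0,t_0)\le C_3\inf_{x_0+K(M,\tau)}u(\cdot,t_0+C_2\tau).\tag{H}$$
For $\tau=M^{2-\bar p}\rho^{\bar p}$, the cube $\mathcal K_\rho(M)$ of [CMV] is $\frac12K(M,\tau)$. So (H) is the inequality of that paper, up to renaming constants.

### Previous results

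Ciani, Mosconi and Vespri [CMV] proved (H) for (1.1) when
$$2<p_i<P\ \text{ for all } i,\qquad \bar p<N.$$
Their constants depend on an abstractly constructed Barenblatt solution. They asked whether (H) persists for $P\le\max p_i<\bar p(1+2/N)$, where solutions are still locally bounded. To my knowledge, theirs is the best available range for (H) with unequal exponents. For equal exponents, the classical range is $p>2N/(N+1)$; see [DGV1].

The closest other results are these.

- Feo, Vázquez and Volzone [FVV] constructed fundamental solutions for anisotropic fast diffusion.
- Ciani, Henriques, Savchenko and Skrypnik [CHSS] proved expansion of positivity with measurable coefficients when the gap between the exponents is sufficiently small. This follows the elliptic result [DGV2].
- Ciani, Galeotti and Skrypnik [CGS] proved Harnack inequalities for the homogeneous, Trudinger-type variant of (1.1). They note that continuity of bounded solutions of (1.1) is not known in general.
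- Byun and Kim [BK] found the sharp range for the *elliptic* Harnack inequality when all $p_i\ge2$. It is $\bar p\ge N$ or $\max p_i<(N-1)\bar p/(N-\bar p)$.

### New results

Write $E(\xi)=\sum_i|\xi_i|^{p_i}$, and let $R_i$ change the sign of the $i$-th coordinate. Our positive results hold for
$$\partial_tu=\operatorname{div}A(t,Du),\tag{1.2}$$
where $A:\mathbb R\times\mathbb R^N\to\mathbb R^N$ is measurable in $t$, continuous in $\xi$, and satisfies, for all $i$,
$$\begin{gathered}A(t,\xi)\cdot\xi\ge\Lambda^{-1}E(\xi),\qquad |A_i(t,\xi)|\le\Lambda E(\xi)^{1/p_i'},\\ (A(t,\xi)-A(t,\xi'))\cdot(\xi-\xi')\ge0,\qquad A(t,R_i\xi)=R_iA(t,\xi).\end{gathered}\tag{1.3}$$
This includes (1.1), and more generally $A_i=a_i(t)|\xi_i|^{p_i-2}\xi_i$ with $\Lambda^{-1}\le a_i\le\Lambda$. The *data* are $N$, the $p_i$ and $\Lambda$. The only restriction on the exponents is
$$p_+<P.\tag{R}$$

**Theorem 1 (Harnack inequality).** Assume (1.3) and (R). Every weak solution of (1.2) is locally Hölder continuous. Nonnegative solutions satisfy (H), with constants that are computable from the data.

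Some directions may be fast ($p_i<2$), some linear and some slow. The condition $\bar p<N$ is not needed.

**Theorem 2 (weak Harnack inequality).** Assume (1.3) and (R). There is $D_0\ge1$, depending only on the data, with the following property. For each $D\ge D_0$ there are $c\in(0,1)$ and $L\ge1$, depending only on $D$ and the data, such that every supersolution $u\ge0$ in $K(h,L\tau)\times[0,3D\tau]$ satisfies
$$\frac1{|K(h,\tau)|}\int_{K(h,\tau)}u(x,0)\,dx\ge2^{-N}h\quad\Longrightarrow\quad u\ge ch\ \text{ a.e. in }K(h,\tau)\times[D\tau,3D\tau].$$

**Theorem 3 (sharpness).** If $p_+\ge P$, then each of the two inequalities in (H) fails for (1.1), for every choice of constants, even among bounded continuous solutions.

Thus **(H) holds for (1.1) if and only if (R) holds.** The question in [CMV] has a negative answer, including at the endpoint. The parabolic and elliptic thresholds also differ. For $N=3$ and exponents $(2.1,\,2.1,\,3.5)$, the elliptic inequality holds by [BK], while (H) fails.

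**Theorem 4 (coefficients measurable in $x$).** Let $1<p<q$, $p_1=p$, $p_2=\dots=p_N=q$, and assume $\bar p<N$. There are $\Lambda\ge1$, measurable functions $a_i:\mathbb R^N\to[\Lambda^{-1},\Lambda]$, and a weak solution $u$ of
$$\sum_i\partial_i\big(a_i(x)|\partial_iu|^{p_i-2}\partial_iu\big)=0\quad\text{in }\mathbb R^N$$
such that $|u|\le2$, $E(Du)\in L^1_{loc}$, and $u$ is locally Lipschitz in $\mathbb R^N\setminus\{0\}$. Moreover $u=\pm2$ on the positive and negative $x_1$-axis respectively, and $u=0$ on $\{x_1=0\}\setminus\{0\}$.

This $u$ has no continuous representative. The nonnegative solution $2-u$ violates the second inequality of (H) at points of $\{x_1=0\}$ near the origin. This happens inside the range of [CMV], for example when $N=3$ and $2<p<q<3$.

Since $\Lambda$ depends on $p$ and $q$, there is no conflict with the small-gap results [CHSS, DGV2]. The continuity theorems of [LS, DMV] concern the same pattern of exponents and are sometimes quoted as covering rough coefficients. I have not compared their precise hypotheses with this example. Theorem 4 shows that no such statement can cover arbitrary uniformly elliptic measurable $a_1,\dots,a_N$.

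### Method

We use no Barenblatt solution in proving Theorems 1 and 2. Condition (R) is exactly what truncation estimates of Boccardo–Gallouët type [BG] need to make a solution of unit mass, and its flux, equi-integrable. So for a definite time the mass can neither escape nor stay near the coordinate hyperplanes. Aleksandrov reflection turns this into a pointwise lower bound.

Reflection was used for lower bounds in the porous medium equation by Aronson and Caffarelli [AC], and it appears for (1.1) in [FVV]. The proof of Theorem 4 uses a lamination, a standard device in homogenization.

## 2. Preliminaries

Write $K_r=(-r,r)^N$. Unless stated otherwise, $C$ depends only on the data.

A *weak solution* in $\Omega\times I$ is a function $u\in C(I;L^2_{loc}(\Omega))$ with $\partial_iu\in L^{p_i}_{loc}$ that satisfies (1.2) in distributions. For a *supersolution*, $=$ is replaced by $\ge$. By (1.3), $A$ is odd in $\xi$. Hence $k\pm u$ is a solution whenever $u$ is.

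**Scaling.** With $r_i=r_i(h,\tau)$, we have $(h/r_i)^{p_i}=h^2/\tau$ for every $i$. Therefore
$$\tilde u(y,s)=h^{-1}u\big(x_0+(r_iy_i)_i,\ t_0+\tau s\big)$$
solves an equation satisfying (1.3) with the same $\Lambda$. Unit mass for $\tilde u$ corresponds to the mass
$$m(h,\tau):=h\prod_ir_i=(h^{P-2}\tau)^{N/\bar p}\tag{2.1}$$
for $u$.

**The Dirichlet problem.** Let $K$ be a box. Let $X$ be the space of $v\in L^2(K\times(0,T))\cap L^1(0,T;W^{1,1}_0(K))$ with $\partial_iv\in L^{p_i}$ for all $i$. Smooth functions with compact support in $x$ are dense in $X$, by dilation and mollification. We use three standard facts from the theory of monotone operators [L, Ch. 2].

- **Existence.** For $g\in L^2(K)$ there is a solution $v\in X\cap C([0,T];L^2(K))$ with $v(0)=g$.
- **Chain rule.** Let $\varphi$ be Lipschitz and piecewise $C^1$ with $\varphi(0)=0$, and let $\Phi(z)=\int_0^z\varphi$. Then this solution satisfies
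$$\int_K\Phi(v(t_2))+\int_{t_1}^{t_2}\!\!\int_K\varphi'(v)\,A(t,Dv)\cdot Dv=\int_K\Phi(v(t_1)).\tag{2.2}$$
- **Comparison.** Let $v$ be a solution and $u$ a supersolution, both in $C([0,T];L^2(K))$ and of finite energy. If $(v-u)_+\in X$ and $v(0)\le u(0)$, then $v\le u$. This follows by testing with $(v-u)_+$, using Steklov averages.

The next inequality is classical. We include the proof to show that it needs no restriction on $\bar p$.

**Lemma 2.1.** Let $s\in\{1,2\}$ and $\ell=\bar p(1+s/N)$. For compactly supported $w\in L^s(\mathbb R^N)$ with $\partial_iw\in L^{p_i}$,
$$\int|w|^\ell\le C\Big(\int|w|^s\Big)^{\bar p/N}\int E(Dw).$$

*Proof.* By mollification we may take $w$ smooth. Let $I=\int|w|^\ell$ and $t_i=1+\ell/p_i'$, so that $\sum_it_i=N\ell-s$. By the Gagliardo–Loomis–Whitney inequality and Hölder's inequality,
$$\Big(\int|w|^{\frac{N\ell-s}{N-1}}\Big)^{N-1}\le\prod_i\int\big|\partial_i|w|^{t_i}\big|\le\prod_it_iI^{1/p_i'}\|\partial_iw\|_{p_i}\le CI^{N-N/\bar p}\Big(\int E(Dw)\Big)^{N/\bar p}.$$
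By Hölder's inequality again, $I^N$ is at most $\int|w|^s$ times the left side. Rearranging gives the claim. ∎

## 3. From mass to pointwise positivity

In Sections 3–5 we assume (1.3) and (R). Put $c_0=2^{-N-2}$.

**Proposition 3.1.** There are $\varepsilon,\delta\in(0,\frac14)$, depending only on the data, with the following property. Let $u\ge0$ be a supersolution in $K(h,\tau)\times[0,3\delta\tau]$ with
$$\int_{\varepsilon K(h,\tau)}u(x,0)\,dx\ge m(h,\tau).$$
Then $u(\cdot,t)\ge c_0h$ a.e. in $\varepsilon K(h,\tau)$ for every $t\in[\delta\tau,3\delta\tau]$.

*Proof.* By scaling, take $h=\tau=1$. Let $v$ solve the Dirichlet problem in $K_1\times(0,1)$ with initial datum
$$g=\frac{u(\cdot,0)\mathbf 1_{K_\varepsilon}}{\int_{K_\varepsilon}u(\cdot,0)}.$$
Then $\int g=1$. By comparison, $v\ge0$, and $v\le u$ up to time $3\delta$. It suffices to bound $v$ from below. The constants in Steps 1 and 2 do not depend on $\varepsilon$.

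*Step 1: equi-integrability.* Use (2.2) with $\varphi(z)=\min\{j(z-k)_+,1\}$ and let $j\to\infty$. This shows that
$$t\mapsto\int(v(t)-k)_+\quad\text{is nonincreasing for each }k\ge0.\tag{3.1}$$
In particular $\int v(t)\le1$. Testing with $v_k=\min\{v,k\}$ gives
$$\iint E(Dv_k)\le\Lambda k.$$
Lemma 2.1 with $s=1$ then gives $\iint v_k^P\le Ck$. For measures in $K_1\times(0,1)$, we obtain
$$|\{v>k\}|\le Ck^{1-P},\qquad |\{E(Dv)>k^P\}|\le|\{v>k\}|+k^{-P}\Lambda k\le Ck^{1-P}.$$
Thus $H=\max\{v,E(Dv)^{1/P}\}$ satisfies $\iint H^a\le C(a)$ for every $0<a<P-1$.

Now $v\le H$ and $|A_i(t,Dv)|\le\Lambda H^{P-P/p_i}$. Condition (R) says precisely that
$$1<P-1\qquad\text{and}\qquad P-P/p_i<P-1\ \text{ for all } i.$$
So there is $\gamma>1$, depending only on the data, such that
$$\int_0^1\!\!\int_{K_1}\big(v^\gamma+|A(t,Dv)|^\gamma\big)\le C.\tag{3.2}$$

*Step 2: the mass does not escape.* Test the equation with a fixed $\zeta\in C_c^\infty(K_1)$ such that $0\le\zeta\le1$ and $\zeta=1$ on $K_{1/2}$. By (3.2),
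$$\int v(t)\ge1-Ct^{1-1/\gamma}.$$
Fix $\delta<\frac14$ so that $\int v(t)\ge\frac34$ for all $t\le3\delta$.

*Step 3: the mass leaves the coordinate hyperplanes.* Let $t\in[\delta,3\delta]$. By (3.1) and (3.2),
$$\int(v(t)-k)_+\le\frac1\delta\int_0^\delta\!\!\int(v-k)_+\le\frac C\delta k^{1-\gamma}.$$
Fix $k$ so that the right side is at most $\frac14$. The set $S=\{x\in K_1:\min_i|x_i|\le3\varepsilon\}$ has measure at most $3N2^N\varepsilon$. Fix $\varepsilon<\frac14$ so that $k|S|\le\frac14$. Then $\int_Sv(t)\le\frac12$, and hence
$$\int_{K_1\setminus S}v(t)\ge\tfrac14.\tag{3.3}$$

*Step 4: reflection.* Fix $i$ and $\lambda\in(\varepsilon,1)$. Let $v^\lambda$ be the reflection of $v$ in the plane $\{x_i=\lambda\}$. By the symmetry in (1.3), $v^\lambda$ solves (1.2) in the box $K_1\cap\{x_i>\lambda\}$.

In this box $v(0)=0\le v^\lambda(0)$. On the face $\{x_i=\lambda\}$ we have $v=v^\lambda$, and on the other faces $v=0\le v^\lambda$. By comparison, $v(t)\le v^\lambda(t)$ a.e. in the box, for every $t$. The symmetric statement holds for $\lambda\in(-1,-\varepsilon)$.

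If $|a|<\varepsilon$ and $3\varepsilon<|b|<1$, then $\lambda=(a+b)/2$ has the sign of $b$, and $\varepsilon<|\lambda|<|b|$. So replacing a coordinate equal to $b$ by $a$ does not decrease $v(\cdot,t)$, outside a null set of choices. Change the coordinates one at a time and use Fubini's theorem. We get
$$v(x,t)\ge v(y,t)\qquad\text{for a.e. }(x,y)\in K_\varepsilon\times(K_1\setminus S).$$
Integrating in $y$ and using (3.3) gives $v(x,t)\ge2^{-N}/4=c_0$. ∎

**Proof of Theorem 2.** Take $h=\tau=1$, so the hypothesis is $\int_{K_1}u(\cdot,0)\ge1$. Put $\tau'=D/\delta$ and $h'=(\tau')^{-1/(P-2)}$. Then
$$m(h',\tau')=1,\qquad r_i(h',\tau')^{p_i}=(\tau')^{(P-p_i)/(P-2)}.$$
These exponents are positive by (R). Hence $\varepsilon K(h',\tau')\supset K_1$ for all $D\ge D_0$, if $D_0$ is large enough. Choose $L$ with $K(1,L)\supset K(h',\tau')$. Proposition 3.1 gives the conclusion with $c=c_0h'$. ∎

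## 4. From a pointwise value to mass

Write $Q_r^-=K_r\times(-r,0)$.

**Lemma 4.1.** Let $u$ be a solution in $Q_1^-$ with $\sup_{-1<t<0}\int_{K_1}u_+(t)\le\mu$. Then $u\le C_*(\mu)$ a.e. in $Q^-_{1/2}$, where $C_*(\mu)\ge1$ depends only on $\mu$ and the data.

*Proof.* Here constants may depend on $\mu$. For $\frac12\le r<R\le1$, let $0\le\eta\le1$ be a cutoff that equals $1$ on $Q_r^-$ and vanishes near the parabolic boundary of $Q_R^-$. We take $|\partial_t\eta|+|D\eta|\le C/(R-r)$.

*Step 1: integrability.* Let $w=\min\{u_+,j\}$ and $f(r)=\iint_{Q_r^-}w^P$. Lemma 2.1 with $s=1$, applied to $w\eta^{p_+}$, gives
$$f(r)\le C\iint_{Q_R^-}E(Du_+)\eta^{p_+}+\frac C{(R-r)^{p_+}}\iint_{Q_R^-}(1+w^{p_+}).\tag{4.1}$$
Since $p_+<P$, Young's inequality bounds the last term by $\frac12f(R)+C(R-r)^{-\beta}$, where $\beta=p_+P/(P-p_+)$.

We use the absorption lemma [G, Lemma 6.1]: if a bounded $f\ge0$ satisfies $f(r)\le\frac12f(R)+a(R-r)^{-\beta}$ for $\frac34\le r<R\le1$, then $f(\frac34)\le C(\beta)a$. Since $u$ has finite energy, this bounds $f(\frac34)$ independently of $j$. The argument applies in any cylinder and also to $-u$. Hence $u\in L^P_{loc}\subset L^{p_+}_{loc}$.

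*Step 2: a universal $L^P$ bound.* We may now test the equation with $w\eta^{p_+}$, where $w=(u-k)_+$ and $k\ge0$. By (1.3) and Young's inequality,
$$\sup_t\int w^2\eta^{p_+}+\iint E(Dw)\eta^{p_+}+\iint E\big(D(w\eta^{p_+})\big)\le\frac C{(R-r)^{p_+}}\iint_{Q_R^-}\big(w^{p_+}+\mathbf 1_{\{w>0\}}\big).\tag{4.2}$$
Insert (4.2) with $k=0$ into (4.1) with $j=\infty$, and absorb again. This gives $\iint_{Q^-_{3/4}}u_+^P\le C$.

*Step 3: De Giorgi iteration.* For $k\ge1$ set
$$k_n=k(2-2^{-n}),\qquad \rho_n=\tfrac12+2^{-n-2},\qquad Y_n=\iint_{Q^-_{\rho_n}}(u-k_n)_+^{p_+}.$$
Then $Y_0\le C$, and
$$|\{u>k_{n+1}\}\cap Q^-_{\rho_n}|\le(2^{n+1}/k)^{p_+}Y_n.$$
Use (4.2) at level $k_{n+1}$ with $r=\rho_{n+1}$ and $R=\rho_n$. Its right side is at most $C4^{np_+}Y_n$. Let $\ell=\bar p(1+2/N)$ and $\theta=p_+/\ell<1$. Hölder's inequality and Lemma 2.1 with $s=2$ give
$$Y_{n+1}\le C\big(4^{np_+}Y_n\big)^{(1+\bar p/N)\theta}\big((2^{n+1}/k)^{p_+}Y_n\big)^{1-\theta}\le Ck^{-p_+(1-\theta)}b^nY_n^{1+\theta\bar p/N},$$
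with $b$ depending only on the data. If $k$ is large in terms of $\mu$ and the data, then $Y_n\to0$ by fast geometric convergence [G, Lemma 7.1]. Thus $u\le2k$ in $Q^-_{1/2}$. ∎

*Remark.* In [CMV], solutions are only required to lie in $L^\infty_{loc}(L^2_{loc})$ in place of $C(L^2_{loc})$. Step 1 applies to them unchanged. Once $u\in L^{p_+}_{loc}$, continuity into $L^2_{loc}$ follows from the equation in the usual way. So the two classes agree under (R).

## 5. Proof of Theorem 1

**Hölder continuity.** By Lemma 4.1 applied to $\pm u$, solutions are locally bounded. Take $D=D_0$ in Theorem 2, with the corresponding $c$ and $L$. Put $\theta=1-c$ and fix $\Gamma>\max\{L,2D\}$.

Suppose $0\le u\le1$ in $Q(1,\Gamma)$. At time $-2D$, one of $u$ and $1-u$ has mean at least $\frac12$ over $K_1$. Theorem 2 then gives $\operatorname{osc}_{Q(1,1)}u\le\theta$, where osc denotes essential oscillation. By scaling,
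$$\operatorname{osc}_{Q(\omega,\Gamma\tau)}u\le\omega\quad\Longrightarrow\quad\operatorname{osc}_{Q(\omega,\tau)}u\le\theta\omega.$$
Since all $p_i>1$, we have $Q(\theta\omega,\theta\tau)\subset Q(\omega,\tau)$. Starting from $\operatorname{osc}_{Q(\omega,\tau_0)}u\le\omega$, induction gives
$$\operatorname{osc}_{Q(\theta^n\omega,\,(\theta/\Gamma)^n\tau_0)}u\le\theta^n\omega.$$
Each side length of these cylinders is a decreasing geometric sequence. The same $\omega$ and $\tau_0$ work at all centres in a compact set. Hence $u$ has a locally Hölder continuous representative.

**Choice of constants.** Let $C_1=2C_*(1)$. Lemma 4.1, continuity and scaling give the following for a solution $u\ge0$ in $(y+K(h,\tau))\times(t-\tau,t)$:
$$u(y,t)\ge C_1h\quad\Longrightarrow\quad\int_{y+K(h,\tau)}u(\cdot,s)\ge m(h,\tau)\ \text{ for some }s\in(t-\tau,t).\tag{5.1}$$

Let $h_*=2C_1/c_0$. Fix $D\ge D_0$ so large that $\varepsilon K(h_*,D/\delta)\supset K_2$, and put $C_2=D$. By (R) and (2.1), we can fix $\lambda\ge1$ with
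$$m(\lambda,\lambda^{2-p_+})=\lambda^{(P-p_+)N/\bar p}\ge m(h_*,D/\delta).\tag{5.2}$$

By scaling, assume $(x_0,t_0)=(0,0)$ and $M=\tau=1$, so that $u(0,0)=C_1$. The arguments below take place in a bounded cylinder determined by the data. We take $C_3$ so large that $Q(1,C_3)$ contains it.

**The lower bound.** By (5.1), $\int_{K_1}u(\cdot,s)\ge1$ for some $s\in(-1,0)$. Since $D\in[s+D,s+3D]$, Theorem 2 gives $u(\cdot,D)\ge c$ on $K_1$, where $c$ now corresponds to this $D$.

**The upper bound.** Suppose $u(y,-D)\ge C_1\lambda$ for some $y\in K_1$. We have $\lambda^{2-p_+}\le1$ and $K(\lambda,\lambda^{2-p_+})\subset K_1$. So (5.1) and (5.2) give a time $s\in(-D-1,-D)$ with
$$\int_{K_2}u(\cdot,s)\ge m(h_*,D/\delta).$$
Since $0\in[s+D,s+3D]$, Proposition 3.1 yields $u(0,0)\ge c_0h_*=2C_1$. This is a contradiction. Hence $\sup_{K_1}u(\cdot,-D)\le C_1\lambda$.

Enlarging $C_3$ so that $C_3\ge\max\{D,\lambda,C_1/c\}$ proves (H). ∎

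## 6. Proof of Theorem 3

Let $p_+\ge P$. Suppose that one of the two inequalities in (H) holds for all bounded continuous nonnegative solutions of (1.1). We show that this contradicts the bound on the total mass.

### A consequence of either inequality

There are $c\in(0,1)$ and $B\ge1$ with the following property.

**(F)** If $h=u(x_0,t_0)>0$ and $u$ is such a solution in $(x_0,t_0)+Q(h,B\tau)$, then $u(\cdot,t_0+\tau)\ge ch$ on $x_0+cK(h,\tau)$.

Multiplying $h$ or $\tau$ by a fixed factor multiplies each $r_i$ by a fixed factor. So (F) follows at once from the second inequality in (H).

If instead the first inequality holds, put $k=h/(2C_3)$ and
$$G=\big\{(x,t):\ 0<t-t_0\le\tau,\ \ x-x_0\in K\big(k/C_1,(t-t_0)/C_2\big)\big\}.$$
Suppose $u=k$ at a point of $G$. For $B$ large, the first inequality applies at that point and gives $h\le C_3k=h/2$, which is false. The set $G$ is connected and has $(x_0,t_0)$ in its closure. Therefore $u>k$ on $G$, and (F) follows.

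### Solutions of finite mass

Let $g\ge0$ be Lipschitz with compact support. Let $u\in C([0,\infty);L^2(\mathbb R^N))$ be the $L^2$ gradient flow of $\sum_ip_i^{-1}\int|\partial_iv|^{p_i}$ starting from $g$. It solves (1.1).

The subdifferential of this functional is completely accretive, as one sees by testing with nondecreasing Lipschitz functions of a difference. So the flow preserves order and contracts every $L^r$ norm, $1\le r\le\infty$ [BC]. It also commutes with translations. Together with the energy identity, this gives
$$0\le u\le\|g\|_\infty,\qquad\|u(t)\|_1\le\|g\|_1,\qquad\operatorname{Lip}u(t)\le\operatorname{Lip}g,\qquad\iint E(Du)\le\tfrac12\|g\|_2^2.\tag{6.1}$$
In particular $u$ is continuous on $\mathbb R^N\times[0,\infty)$, and $u(x,t)\to0$ as $|x|\to\infty$ for each $t$.

### Case 1: $P\le2$

Take $g\not\equiv0$ and $t_1>0$ with $u(t_1)\not\equiv0$. Put $\tau=t_1/(2B)$. Every sufficiently small $h\in(0,1)$ is a value of $u(\cdot,t_1)$. By (F) and (2.1),
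$$|\{u(\cdot,t_1+\tau)\ge ch\}|\ge(2c)^N\frac{(h^{P-2}\tau)^{N/\bar p}}h\ge\frac{(2c)^N\tau^{N/\bar p}}h.$$
Integrating in $h$ near $0$ gives $\|u(t_1+\tau)\|_1=\infty$. This contradicts (6.1).

### Case 2: $P>2$

After relabelling, $p_N=p_+\ge P>2$.

*Claim. There is $g$ supported in $\{x_N\le0\}$ such that $u$ is positive somewhere in $\{x_N>0\}$.*

Let $b(x_N,t)$ be a translate of the explicit one-dimensional Barenblatt solution with exponent $p_N$. We choose it so that $b(\cdot,0)$ is Lipschitz and supported on a compact interval with right endpoint $0$. Its support expands, so $b(\cdot,1)\not\equiv0$ on $(0,\infty)$. It also solves (1.1).

Write $x=(x',x_N)$. Choose nonnegative, nonzero $\zeta,\chi\in C_c^\infty(\mathbb R^{N-1})$ with $\chi=1$ on $\operatorname{supp}\zeta$. For $R\ge1$ let $g=b(x_N,0)\chi(x'/R)$. Test the difference of the equations for $u$ and $b$ with $(u-b)\zeta(x'/R)$, which is admissible by (6.1). The initial term vanishes. Monotonicity, Young's inequality and (6.1) give
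$$\int(u-b)^2(x,1)\,\zeta(x'/R)\,dx\le\frac CR\sum_{i<N}\int_0^1\!\!\int_{\{x'/R\in\operatorname{supp}\zeta\}}\big(|\partial_iu|^{p_i}+u^{p_i}+b^{p_i}\big)\le CR^{N-2},$$
with $C$ independent of $R$. If $u(\cdot,1)$ vanished on $\{x_N>0\}$, the left side would be at least a positive constant times $R^{N-1}$. So the claim holds for large $R$.

Fix such a $g$. Extended by zero to negative times, $u$ is a bounded continuous solution in $\{x_N>0\}\times\mathbb R$. Consider any point with $x_N=\ell>0$ at which $u=h>0$. Property (F) applies there with
$$\tau=B^{-1}h^{2-p_N}(\ell/2)^{p_N},$$
because $r_N(h,B\tau)=\ell/2$. It has two consequences.

First, $u$ is positive at a later point with $x_N=(1+\frac c4B^{-1/p_N})\ell$. Repeating this, $u$ is positive at points with arbitrarily large $\ell$.

Second, since $P\le p_N$ and $h\le\|g\|_\infty$,
$$\|g\|_1\ge c(2c)^Nm(h,\tau)=c'\big(h^{P-p_N}\ell^{p_N}\big)^{N/\bar p}\ge c'\big(\|g\|_\infty^{P-p_N}\ell^{p_N}\big)^{N/\bar p},$$
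where $c'>0$ does not depend on the point. This bounds $\ell$, a contradiction. ∎

## 7. Proof of Theorem 4

Write $x=(s,z)\in\mathbb R\times\mathbb R^n$, where $n=N-1$. Set
$$r=\Big(\sum_j|z_j|^{q'}\Big)^{1/q'},\qquad\rho=r^{q/p},\qquad y=s/\rho,$$
$$\kappa=1-p+\frac{np}q,\qquad\alpha=\frac p{q-p},\qquad\beta=(\alpha+1)(p-1).$$
The assumption $\bar p<N$ is equivalent to $\kappa>0$. We will use the identities
$$r^{-n}\rho^\kappa=\rho^{1-p},\qquad r\rho^{-p}=r^{1-q},\qquad\beta+1=\alpha(q-1),\qquad(\alpha+1)p=\alpha q.\tag{7.1}$$
We write $f\asymp g$ if $f/g$ lies a.e. between two positive constants depending only on $N,p,q$. In particular, $f$ and $g$ then have the same sign.

### Step 1: reduction to two variables

We construct locally Lipschitz functions $u(s,r)$ and $\psi(s,r)$ on $\{r>0\}$, with $u$ odd and $\psi$ even in $s$. Subscripts denote derivatives. Put
$$F=r^{1-n}\psi_r,\qquad G=-r^{1-n}\psi_s.$$
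We will arrange that
$$F\asymp|u_s|^{p-2}u_s,\qquad G\asymp|u_r|^{q-2}u_r.\tag{7.2}$$

Consider the field $\sigma=(F,Gz/r)$. Since $z\cdot D_zr=r$,
$$\operatorname{div}\sigma=F_s+r^{1-n}(r^{n-1}G)_r=0$$
in distributions on $\{z\ne0\}$. The choice of norm gives $|\partial_{z_j}r|^{q-2}\partial_{z_j}r=z_j/r$. So (7.2) means that $\sigma_i=a_i|\partial_iu|^{p_i-2}\partial_iu$, with measurable coefficients
$$a_1=\frac F{|u_s|^{p-2}u_s}\asymp1,\qquad a_2=\dots=a_N=\frac G{|u_r|^{q-2}u_r}\asymp1.$$
By parity it suffices to work in $\{s\ge0\}$.

### Step 2: the region $0\le y\le1$

Put
$$u=y,\qquad\psi=\rho^\kappa\exp\Big(\frac{\kappa(y^q-1)}{8q}\Big).$$
Then $u_s=1/\rho$ and $u_r=-(q/p)\,y/r$. By (7.1),
$$F=\frac{q\kappa}p\Big(1-\frac{y^q}8\Big)r^{-n}\psi\asymp\rho^{1-p},\qquad G=-\frac\kappa8\,\frac{y^{q-1}}\rho\,r^{1-n}\psi\asymp-(y/r)^{q-1}.$$
Thus (7.2) holds in this region. At $y=1$ we have $u=1$ and $\psi=\rho^\kappa$.

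### Step 3: the region $y\ge1$

Use the coordinates $X=\log s$ and $Y=\log\rho$, and put $\eta=X-Y=\log y\ge0$. Fix $b_*\in(0,1)$ and then $\mu>0$ such that
$$b_*(\beta+\kappa/2)>\beta,\qquad(1+\mu)b_*<1.$$
Let $b(\eta)=b_*\min\{\eta,1\}$. Let $d(\eta)$ be the continuous function that equals $-\kappa/8$ on $[0,1]$, is affine on $[1,2]$, and equals $\beta$ on $[2,\infty)$. Then
$$\inf_{\eta\ge0}\big[b\,(d+\kappa/2)-d\big]>0.\tag{7.3}$$
Indeed, the bracket is at least $\kappa/8$ on $[0,1]$. On $[1,\infty)$ it is at least $b_*(\beta+\kappa/2)-\beta$.

For $\theta\in[0,1]$ let $\chi(b,\theta)=\min\{\theta,b(1-\theta)\}$, and extend this $1$-periodically in $\theta$. This sawtooth is jointly Lipschitz for $0\le b\le1$. It has slopes $1$ and $-b$ in $\theta$, and it vanishes when $b=0$. For small $\epsilon>0$ put
$$\omega=\epsilon\,\chi\big(b(\eta),(X+Y)/\epsilon\big),$$
$$U=\alpha\eta+\alpha(1+\mu)\omega,\qquad\Psi=\kappa Y-\int_0^\eta d(t)\,\mathrm dt-\big(d(\eta)+\kappa/2\big)\omega,$$
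and define
$$u=2-e^{-U},\qquad\psi=e^\Psi.$$
These functions agree with those of Step 2 at $y=1$, and $1\le u<2$.

We have $0\le\omega\le\epsilon$. Almost everywhere, $\omega_X$ and $\omega_Y$ both equal the slope of the sawtooth, up to a uniform error $O(\epsilon)$. Up to uniform errors $O(\epsilon)$, the derivatives of $U$ and $\Psi$ are therefore:

| | slope $1$ | slope $-b$ |
|---|---|---|
| $U_X$ | $\alpha(2+\mu)>0$ | $\alpha(1-(1+\mu)b)>0$ |
| $\Psi_Y$ | $\kappa/2>0$ | $\kappa+d+b(d+\kappa/2)>0$ |
| $U_Y$ | $\alpha\mu>0$ | $-\alpha(1+(1+\mu)b)<0$ |
| $-\Psi_X$ | $2d+\kappa/2>0$ | $d-b(d+\kappa/2)<0$ |

All entries are bounded. They are also bounded away from zero, by $d\ge-\kappa/8$, the choice of $\mu$, and (7.3). Fix $\epsilon$ small enough. Then
$$U_X\asymp\Psi_Y\asymp1,\qquad U_Y\asymp-\Psi_X,\qquad|U_Y|\asymp1.$$

Moreover $e^{-U}\asymp y^{-\alpha}$ and $\psi\asymp\rho^\kappa y^{-\beta}$. Using $s=y\rho$ and (7.1), we find
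$$u_s=\frac{e^{-U}U_X}s\asymp\frac{y^{-\alpha-1}}\rho,\qquad F=\frac qp\,r^{-n}\psi\,\Psi_Y\asymp\rho^{1-p}y^{-\beta},$$
$$u_r=\frac qp\,\frac{e^{-U}U_Y}r\asymp\frac{y^{-\alpha}}r\,U_Y,\qquad G=-\frac{r^{1-n}\psi\,\Psi_X}s\asymp r^{1-q}y^{-\beta-1}U_Y.$$
Since $\beta=(\alpha+1)(p-1)$ and $\beta+1=\alpha(q-1)$, this proves (7.2) in this region.

### Step 4: the axis and the origin

The estimates of Steps 2 and 3, together with (7.1), give
$$E(Du)\le C(|s|+\rho)^{-p}.$$
The set $\{|s|+\rho<t\}$ has measure $Ct^{1+np/q}=Ct^{p+\kappa}$. Since $\kappa>0$, it follows that $E(Du)\in L^1_{loc}(\mathbb R^N)$, and hence $\sigma_i\in L^{p_i'}_{loc}$.

As $y\to\pm\infty$ we have $u\to\pm2$. So $u$ extends continuously to the two open half-axes, with values $\pm2$. Its gradient is locally bounded away from the origin, so $u$ is locally Lipschitz there. Being bounded and absolutely continuous on almost all coordinate lines, it belongs to $W^{1,1}_{loc}(\mathbb R^N)$.

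It remains to check that $\operatorname{div}\sigma=0$ across $\{z=0\}$. Since $\beta>0$, we have $\int_{\mathbb R}|\psi_s|\,ds\le C\rho^\kappa$. Multiply a test function by a cutoff in $r$ that vanishes for $r\le t$ and equals $1$ for $r\ge2t$. The term containing the derivative of the cutoff is bounded by
$$\frac Ct\int_{\{t<r<2t\}}r^{1-n}\int_{\mathbb R}|\psi_s|\,ds\,dz\le Ct^{\kappa q/p}.$$
This tends to $0$ as $t\to0$. Hence $u$ is a weak solution in all of $\mathbb R^N$. ∎
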